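\documentclass[preprint,11pt]{elsarticle}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\Diff}{\operatorname{Diff}^\omega_0}
\newtheorem{mthm}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{cor}[lem]{Corollary}
\newtheorem{defn}[lem]{Definition}
\newtheorem{rem}[lem]{Remark}
\newtheorem{asmp}[lem]{Assumption}
\newtheorem{questi}{Question}

\begin{document}
\begin{frontmatter}
\title{Exact Controllability of Continual Ensembles and of Analytic Diffeomorphisms by Finitely Many Controls}
\author{Claude}
\date{Autonomous unpublished manuscript}

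\begin{abstract}
We show that finitely many controls can steer a continuum of systems, or of points, exactly to a real analytic target. We exhibit a scalar two-input ensemble, with a parameter of any dimension, in which every analytic profile can be steered to every other one. We then prove an exact Rashevsky--Chow theorem for diffeomorphisms. Analytic vector fields on a closed connected manifold are bracket generating if and only if, after multiplication by a suitable finite set of analytic functions, they define a control-linear system which attains every analytic diffeomorphism isotopic to the identity.
\end{abstract}
\end{frontmatter}

\section{Introduction}

\subsection{Motivation}

One open-loop control may have to serve a continuum of systems, or a continuum of initial points of one system. The state is then a function, while the control still has finitely many components. Following the study of the Bloch equation in \cite{LK,BCR}, Agrachev, Baryshnikov and Sarychev \cite{ABS} proposed a Lie algebraic theory of such problems. Their results are exact for finite ensembles and approximate for continual ones. They also raised the problem of steering diffeomorphisms by a finite-dimensional control.

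Results of two kinds are known for diffeomorphisms. With finitely many controls one can attain a \emph{dense} set \cite{AS20,AS22,AK}. Recently Jiang and Chen \cite{JC} did this with two vector fields on every compact homogeneous space; they also survey the earlier work of Lukatskii. With \emph{infinitely many} controls one can attain everything: by a theorem of Agrachev and Caponigro \cite{AC}, the products of bracket generating fields with all smooth functions generate the identity component of the diffeomorphism group of a closed manifold (see also \cite{AT}).

The gap between these results is usually explained by compactness, as in \cite{BMS}. Controls of bounded $L_1$-norm generate a relatively compact set of diffeomorphisms, so the attainable set is meagre in the smooth group. But an analytic system produces only analytic maps, and these themselves form a countable union of compact sets. Compactness therefore leaves open whether finitely many controls can attain all of them. We prove that they can.

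In Section~\ref{model} we treat an explicit ensemble of scalar equations with two controls. By Theorem~\ref{T1}, any analytic profile can be steered exactly to any other one.

The main result is Theorem~\ref{T2} in Section~\ref{RC}. It states that in the analytic category a \emph{finite-dimensional} space of multipliers suffices in the Agrachev--Caponigro theorem. In particular, every closed connected analytic manifold carries a system with finitely many inputs whose attainable set is precisely the group of analytic diffeomorphisms isotopic to the identity. To our knowledge no such system was known on any closed manifold. We deduce exact controllability of continual ensembles of points and of densities, and we allow an arbitrary analytic drift.

Exact controllability in classes of analytic functions is known for some partial differential equations \cite{LR}. Brudnyi \cite{Br} realized convergent germs as return maps of scalar equations with infinitely many coefficients. Beauchard and Marbach \cite{BM} designed a nonlinearity through which one control recovers infinitely many directions. Our vector fields are likewise designed for their purpose.

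\subsection{Definitions of exact controllability}

We consider control-linear systems
\begin{equation}\label{cl}
\dot x=\sum_i u_i(t)g_i(x)
\end{equation}
with finitely many analytic fields $g_i$, which may depend on a parameter $\theta\in\Theta$. The control is always independent of $\theta$ and $x$. Its \emph{length} is $\sum_i\int|u_i|\,dt$.

A change of time turns any integrable control into a bounded measurable one on any prescribed interval $[0,T]$, with the same end-point map. Controls can be run backwards and concatenated. An infinite sequence of controls can be concatenated too, provided that the lengths are summable.

\begin{defn}
An ensemble of systems \eqref{cl} on $M$ is \emph{exactly controllable} if for any analytic $\alpha,\omega:\Theta\to M$ there is a bounded measurable control whose trajectories with $x^\theta(0)=\alpha(\theta)$ satisfy $x^\theta(T)=\omega(\theta)$ for all $\theta$.
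\end{defn}

\begin{defn}
For a single system \eqref{cl} on a closed manifold $M$, a diffeomorphism is \emph{attainable} if it is the end-point map $x(0)\mapsto x(T)$ of a bounded measurable control.
\end{defn}

Attainable diffeomorphisms form a subgroup, independent of $T>0$, of the group $\Diff(M)$ of analytic diffeomorphisms which are smoothly isotopic to the identity.

\subsection{On the Lie algebraic approach}

The method of Lie extensions approximates a target by controls whose lengths grow as the error decreases. To reach the target we need corrections of summable length. Three observations provide them.

First, if one of the fields is a lacunary series, then all harmonics of frequency below $2^q$ are given by brackets of length $O(q^3)$. Second, such brackets can be executed by a very short control, with a loss which Newton's method absorbs.

Third, the error of each Newton step inherits the complex singularities of the lacunary field. To correct it, the next step must use this field in a position where its singularities are slightly closer to the real domain. In the model example a translation achieves this. On a closed manifold we cut the boundary of a complex neighborhood into small pieces and move them one at a time.

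\section{Basic assumptions and Lie extension}

Let $\cN$ be a conjugation-invariant complex submanifold of a complex Euclidean space, and let $\pi$ be a holomorphic retraction of a neighborhood onto $\cN$. Vector fields on $\cN$ and maps into $\cN$ are treated as vector-valued functions, and $\|\cdot\|_D$ is the supremum norm on $D$. They are called \emph{real} if they commute with conjugation. The \emph{real part} of a field $Y$ is $\frac12\big(Y(z)+\overline{Y(\bar z)}\big)$.

\begin{asmp}[scale of domains]\label{scale}
The sets $D(\delta)\subset\cN$, $|\delta|\le\delta_0$, are open and conjugation-invariant. For $\delta<\delta'$ and $z\in D(\delta)$, the retraction $\pi$ maps the ball with center $z$ and radius $c(\delta'-\delta)$ into $D(\delta')$.
\end{asmp}

By the Cauchy inequalities for $Y\circ\pi$, a differentiation costs a factor $C/\delta$ when $D(\delta')$ is replaced by $D(\delta'-\delta)$. Hence, if $\|Y\|$ and $\mu=\sum_i\|P_i-\id\|$, taken on $D(\delta')$, are small compared with $\delta$, then on $D(\delta'-\delta)$
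\begin{equation}\label{comp}
\begin{split}
e^Y&=\id+Y+O(\|Y\|^2/\delta),\\
P_1\circ\cdots\circ P_k&=\id+\textstyle\sum_i(P_i-\id)+O(\mu^2/\delta).
\end{split}
\end{equation}

Throughout, $q$ is a large integer and
\[\eps_q=\exp(-q^9).\]
We call $\delta$ \emph{admissible} if $2^{-q/2}\le\delta\le\delta_0$. The constants $C,c>0$ vary from line to line and do not depend on $q$ or $\delta$. For fixed $B$ and large $q$ we have $C\eps_q^{3/2}\le\eps_{q+B}$.

\begin{defn}
For a fixed finite family of fields, $\cL(m)$ is the set of complex linear combinations of their iterated brackets of length at most $m$, with the sum of the moduli of the coefficients at most $e^m$. Lie polynomials from $\cL(Cq^3)$ are called \emph{short}.
\end{defn}

Clearly $[\cL(m),\cL(m')]\subset\cL(m+m')$. A combination of elements of $\cL(m)$ with coefficients of total modulus at most $e^{m'}$ lies in $\cL(m+m')$. Substituting fixed Lie polynomials for the generators preserves shortness. By the Jacobi identity, a bracket of length $m$ is a signed sum of at most $2^m$ brackets of the form $\ad g_{i_1}\cdots\ad g_{i_{m-1}}g_{i_0}$.

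\begin{lem}\label{pert}
Let $g_i,\tilde g_i$ be holomorphic and bounded by $C$ on $D(0)$. Let $\delta$ be admissible and $\|g_i-\tilde g_i\|_{D(-\delta/2)}\le C\exp(-2^{q/2})$. The values $Z,\tilde Z$ of a short Lie polynomial on the two families satisfy
\[\|Z\|_{D(-\delta)}\le\exp(Cq^4),\qquad\|Z-\tilde Z\|_{D(-\delta)}\le\eps_q .\]
\end{lem}

\begin{proof}
Let $m=Cq^3$. Apply each operator $\ad g_i$ with a loss $\delta/2m$ of the domain. It costs a factor $Cm/\delta\le e^q$. This gives the first bound, and the bound $\exp(Cq^4-2^{q/2})$ for the difference.
\end{proof}

The next lemma is a quantitative form of Kuranishi's interpolation argument \cite{Ku}.

\begin{lem}\label{isol}
Let $F=\sum_k c_kV_k$ have at most $Cq$ terms, with $|c_k|\ge2^{-q^2}$. Let $[E,V_k]=\lambda_kV_k$, where the $\lambda_k$ are distinct integers and $|\lambda_k|\le C2^q$. Then each $V_k$ belongs to $\cL(Cq^2)$ as a Lie polynomial in $E,F$.
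\end{lem}

\begin{proof}
We have $V_k=c_k^{-1}\prod_{l\ne k}(\lambda_k-\lambda_l)^{-1}(\ad E-\lambda_l)F$.
\end{proof}

\begin{prop}[Lie extension with estimates]\label{ext}
Let the fields $g_i$ in \eqref{cl} be real, holomorphic and bounded on $D(0)$. Let $Z$ be the real part of a short Lie polynomial in them, and let $\delta$ be admissible. For large $q$ there is a piecewise constant real control of length at most $2^{-q}$ whose trajectories from $D(-\delta)$ stay in $D(-\delta/2)$ and whose end-point map $S$ satisfies
\[\|S-\id-\eps_qZ\|_{D(-\delta)}\le\eps_q^{3/2}.\]
\end{prop}

The proof is given in the Appendix.

\section{Continual ensemble with two controls: model example}\label{model}

\subsection{Problem setting and result}

Let $\Theta=\R^d/2\pi\mathbb Z^d$ and $M=(0,\infty)$. Let $c_1,\dots,c_{2d}$ be the functions $\cos\theta_1,\sin\theta_1,\dots,\cos\theta_d,\sin\theta_d$. Consider the ensemble
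\begin{equation}\label{ens}
\begin{split}
\dot x^\theta&=u(t)+v(t)F(\theta,x^\theta),\\
F(\theta,x)&=e^{-x}+\sum_{k=0}^\infty\sum_{l=1}^{2d}2^{-k^2}e^{-n_{kl}x}c_l(2^k\theta),
\end{split}
\end{equation}
where $n_{kl}=2^k+2dk+l$. These integers are distinct and at least $2$.

\begin{mthm}\label{T1}
For every $d\ge1$ and $T>0$ the ensemble \eqref{ens} is exactly controllable on $(0,\infty)$.
\end{mthm}

\begin{rem}
The same holds for every closed analytic parameter manifold. Indeed, it embeds analytically into a torus \cite{Gr}, and the logarithms of the profiles extend analytically \cite{Ca}. By contrast, analytic \emph{linear} ensembles with a parameter of dimension at least two are never even $L_2$-approximately controllable \cite{Ch}.
\end{rem}

\subsection{Proof of Theorem \ref{T1}}

We use the fields $\partial_x$ and $F\partial_x$ on $\C^d\times\C$, with $\pi=\id$ and
\[D(\delta)=\{|\im\theta|_\infty<\re x+\delta\}.\]
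Both are bounded on $D(0)$. Let $F_q$ be the part of $F$ with $k\le q$. Then $\|F-F_q\|_{D(-\delta/2)}\le C\exp(-2^q\delta)$, so Lemma~\ref{pert} allows us to compute short brackets with $F_q$ in place of $F$.

\emph{Short brackets.} For $V(a,n)=a(\theta)e^{-nx}\partial_x$ we have
\[[\partial_x,V(a,n)]=-nV(a,n),\qquad [V(a,n),V(a',n')]=(n-n')V(aa',n+n').\]
By Lemma~\ref{isol} each term of $F_q\partial_x$, with its numerical coefficient removed, lies in $\cL(Cq^2)$. Bracketing with $V(1,1)$ raises any exponent $n\ge2$ by one. Equalizing the exponents of a cosine and a sine, we obtain $V(e^{\pm i2^k\theta_l},n)\in\cL(Cq^2)$ for $k\le q$, with $2\le n\le2^k+Cq$.

Let $\mu\in\mathbb Z^d$ and $0<|\mu|_\infty<2^q$. Write each $|\mu_l|$ in binary form and multiply the corresponding factors, at most $dq$ in number, by the second formula. Whenever the two exponents coincide, raise one of them first. This shows that
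\begin{equation}\label{Vmu}
V_\mu=e^{i\langle\mu,\theta\rangle-n(\mu)x}\partial_x\ \text{ is short for some }\ n(\mu)\le|\mu|_1+Cq^2 .
\end{equation}
We put $V_0=\partial_x$ and $n(0)=0$.

\emph{Approaching a constant.} Choose $\sigma>0$ such that $\alpha$ is holomorphic and bounded, with $|\im\alpha|\le1$, on the strip $|\im\theta|_\infty<\sigma$. Use $u$ to translate the profile far to the right, and then put $u=0$, $v=1$. The variable $w=e^x$ starts with a large real part and satisfies $\dot w=1+O(1/|w|)$. Hence $\re w(t)\ge\re w(0)+t/2$ and $w(t)=t+O(\log t)$, uniformly on the strip. Thus $x(t)-\log t\to0$. After another translation the profile is $\sigma+\xi(\theta)$, with $\xi$ as small as we please on the strip.

\emph{Newton iteration.} Put
\[\sigma_k=\sigma(1+2^{-k})/2,\qquad\delta_k=(\sigma_k-\sigma_{k+1})/3,\qquad q_k=q_0+2k .\]
For large $q_0$ each $\delta=\delta_k$ is admissible for $q=q_k$. Suppose that the profile is $\sigma_k+\xi$, where $|\xi|\le\eps_q$ on the strip of half-width $\sigma_k$. The Fourier coefficients satisfy $|\hat\xi_\mu|\le\eps_qe^{-\sigma_k|\mu|_1}$. By \eqref{Vmu} the field
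\[Z=\eps_q^{-1}\sum_{|\mu|_\infty<2^q}\hat\xi_\mu\,e^{n(\mu)\sigma_k}\,V_\mu\]
is short. At $x=\sigma_k$ the coefficient of $\eps_qZ$, and of its real part, is the partial Fourier sum of $\xi$. On the strip of half-width $\sigma_{k+1}$ this sum differs from $\xi$ by at most $\eps_q^2$.

For $\theta$ in this smaller strip, the segment from $(\theta,\sigma_k)$ to $(\theta,\sigma_k+\xi(\theta))$ lies in $D(-2\delta)$, where $|\partial_xZ|\le\exp(Cq^4)$. Lemma~\ref{pert} and Proposition~\ref{ext}, applied to $-Z$, therefore give a control of length at most $2^{-q}$ which brings the profile to $\sigma_k+O(\eps_q^{3/2})$. A translation by $-3\delta$ restores the hypothesis with $k+1$ in place of $k$.

The lengths are summable, the real trajectories stay positive, and the profiles converge to $\sigma/2$. So $\alpha$ is steered exactly to a constant. The same holds for $\omega$. It remains to join the two constants by $u$ and to run the second control backwards. \qed

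\section{Exact version of the Rashevsky--Chow theorem}\label{RC}

\subsection{Formulation of the result}

Let $f_1,\dots,f_r$ be analytic vector fields on a closed connected real analytic manifold $M$ of positive dimension. Given analytic functions $\beta_1,\dots,\beta_k$ on $M$, consider the system with $kr$ scalar inputs
\begin{equation}\label{sys}
\dot x=\sum_{i=1}^k\sum_{j=1}^r u_{ij}(t)\,\beta_i(x)f_j(x).
\end{equation}

\begin{mthm}\label{T2}
The following conditions are equivalent.
\begin{enumerate}
\item[(i)] The iterated Lie brackets of $f_1,\dots,f_r$ span $T_xM$ at every $x\in M$.
\item[(ii)] There are finitely many analytic functions $\beta_i$ such that the set of diffeomorphisms attainable by \eqref{sys} is exactly $\Diff(M)$.
\end{enumerate}
\end{mthm}

\begin{cor}\label{cor}
Under condition \emph{(ii)}, system \eqref{sys} steers exactly, in any time $T>0$:
\begin{enumerate}
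\item[(a)] any analytic embedding $\alpha:\Theta\to M$ of a closed manifold to any analytic embedding $\omega$ smoothly isotopic to it;
\item[(b)] any positive analytic probability density on $M$ to any other one.
\end{enumerate}
\end{cor}

\begin{prop}\label{drift}
Assume \emph{(i)} and let $f_0$ be any analytic field. The $\beta_i$ can be chosen so that, with the drift $f_0$ added to \eqref{sys}, every element of $\Diff(M)$ is the time-$T$ map of an integrable control, for every $T>0$.
\end{prop}

The multipliers which we construct are not polynomial, and their number depends on $M$ and on the fields. We do not settle the following.

\begin{questi}
Do two analytic fields suffice to attain $\Diff(M)$ on every closed $M$? Can polynomial systems, such as those of \cite{AS22,JC}, have this property?
\end{questi}

Condition (ii) makes the family $\{\beta_if_j\}$ transitive. By Nagano's theorem \cite[Ch.~5]{AgSa} it is bracket generating, and (i) follows. From now on we assume (i).

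\subsection{Analytic polyhedra}

Embed $M$ analytically into $\R^d$ \cite{Gr}. Let $\cN\subset\C^d$ be its complexification, and let $\pi$ be the holomorphic extension of the nearest-point projection. For $z\in\cN$ put $\Pi_z=D\pi(z)$ and $W_l(z)=\Pi_ze_l$, where $e_l$ is the standard basis. A field $Y$ with components $Y_l$ equals $\sum_lY_lW_l$.

By (i) and compactness, finitely many brackets of the $f_j$ span all tangent spaces. Using the pseudoinverse of the matrix of these brackets, we write each $W_l$ as their combination with analytic coefficients. Let $U\subset\cN$ be a tubular neighborhood of $M$ such that these coefficients, the $f_j$ and $\pi$ are holomorphic near $\overline U$.

Fix $\eta=10^{-3}$. For small $\kappa,\rho>0$ and a finite set $A\subset\R^d$ put
\[K=\eta/\kappa^2,\qquad\psi_a(z)=1+K\textstyle\sum_l(z_l-a_l)^2,\qquad a\in A .\]
A \emph{face over} $a$ is a triple $j=(a,l,\pm)$ with $1\le l\le d$. Writing $z=x+iy$, we define
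\begin{gather*}
p_j=\mp iz_l/\rho-\psi_a,\qquad h_j=e^{p_j},\\
\varphi_a=\max_{j\text{ over }a}\re p_j=|y|_\infty/\rho-1-K|x-a|^2+K|y|^2 .
\end{gather*}
For a vector of levels $t=(t_a)_{a\in A}$ let
\[\Omega(t)=\Omega^\rho(t)=\{z\in U:\ \varphi_a(z)<t_a\text{ for all }a\in A\}.\]
A scalar in place of $t$ stands for the constant vector. Finally, for $b\in A$ let $X_b(z)=\Pi_z(z-b)$. Near $b$ this field is almost a dilation.

\begin{lem}\label{geom}
One can choose $\kappa$ and $A$, shrink $U$, and choose $\rho_0>0$ so that the following holds for all $\rho\le\rho_0$.
\begin{enumerate}
\item[(a)] We have $M\subset\Omega(-1/2)$, $\Omega(2\eta)\Subset U$, and $|y|_\infty<2\rho$ on $\Omega(2\eta)$. The map $h=(h_j)$ embeds $\Omega(2\eta)$ as a closed submanifold of the polydisc of radius $e^{2\eta}$, and has a holomorphic left inverse near the image.
\item[(b)] If $z\in\Omega(2\eta)$ and $\varphi_a(z)\ge-\eta$, then $|x-a|\le2\kappa$.
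\item[(c)] No $p_j$ has a critical point in $\Omega(2\eta)$.
\item[(d)] If $z\in\Omega(2\eta)$, $j$ is over $a$, $\re p_j(z)\ge-\eta$ and $|a-b|\le8\kappa$, then $\re(X_bp_j)(z)\ge1/2$.
\end{enumerate}
\end{lem}

Constants may now depend on $\rho$, but not on the levels $t$. The functions $\varphi_a\circ\pi$ are Lipschitz, so the families $\delta\mapsto\Omega(t+\delta)$ satisfy Assumption~\ref{scale}. Given $t$, we normalize the faces by $\zeta_j=e^{-t_a}h_j$, for $j$ over $a$.

\begin{lem}\label{expand}
Let $|t_a|\le\eta$ and $0<\delta\le\eta/4$. A bounded holomorphic function $Y$ on $\Omega(t+\delta)$ has on $\Omega(t)$ an expansion
\[Y=\sum_\alpha c_\alpha\zeta^\alpha,\qquad\sum_\alpha|c_\alpha|\le C\delta^{-C}\|Y\|_{\Omega(t+\delta)},\]
where $\alpha$ runs over the nonnegative multi-indices.
\end{lem}

Both lemmas are proved in the Appendix. Put $A_b=\{a\in A:|a-b|\le4\kappa\}$. We now split a field into parts whose nearest singularities lie over a single set $A_b$.

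\begin{lem}\label{cousin}
Let $|t_a|\le\eta/2$ and $0<\delta\le\eta/4$. A bounded real holomorphic field $Y$ on $\Omega(t+\delta)$ equals $\sum_{b\in A}Y_b$ on $\Omega(t)$, where $Y_b$ is real, holomorphic and bounded by $C\delta^{-C}\|Y\|$ on
\[\{z\in U:\ \varphi_a<t_a\text{ for }a\in A_b,\quad\varphi_a<\eta\text{ for }a\notin A_b\}.\]
\end{lem}

\begin{proof}
Call faces $j,j'$ over $a,a'$ \emph{distant} if $|a-a'|>4\kappa$. For such faces, Lemma~\ref{geom}(b) shows that at each point of $\Omega(t+\eta/8)$ one of $\varphi_a,\varphi_{a'}$ is less than $-\eta$. Hence $|\zeta_j\zeta_{j'}|\le e^{-3\eta/8}$ there. By Lemma~\ref{expand} there is an integer $\nu$, independent of $t$, such that each $(\zeta_j\zeta_{j'})^\nu$ has an expansion with $\sum|c_\alpha|\le1/2$.

Expand the components of $Y$ by Lemma~\ref{expand}. In each monomial divisible by some $(\zeta_j\zeta_{j'})^\nu$ with distant $j,j'$, replace one such factor by its expansion, and repeat. Each round at least halves the total modulus of the coefficients being treated. In the limit we get expansions, with at most twice the original sum of moduli, in which no monomial has two distant faces with exponents at least $\nu$.

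In every monomial, therefore, all faces with exponents at least $\nu$ lie over one set $A_b$. Such a monomial is bounded by a constant on the domain in the statement. Collect the terms $c_\alpha\zeta^\alpha W_l$ according to $b$ and take real parts.
\end{proof}

\subsection{Choice of the multipliers}\label{choice}

In this subsection $\rho=\rho_0$. For $b\in A$ put
\[D_b(\delta)=\{z\in U:\ \varphi_a<\delta\text{ for }a\in A_b,\quad\varphi_a<\eta/2+\delta\text{ for }a\notin A_b\}.\]
Let $\zeta_1,\dots,\zeta_N$ be the faces normalized by the levels of $D_b(0)$, so that $|\zeta_j|<e^\delta$ on $D_b(\delta)$.

By Lemma~\ref{geom}(a),(c), the manifold $\Omega(2\eta)$ is Stein, and for each $j$ the functions $W_lp_j$ have no common zero on it. Cartan's Theorem~B \cite{Ho} gives a holomorphic field $E_j$ on $\Omega(2\eta)$ with $E_jp_j=1$, that is, $E_j\zeta_j=\zeta_j$. Put
\[F_j=\sum_{k=0}^\infty2^{-k^2}\zeta_j^{2^k}E_j .\]
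Define finite sets of fields by $\mathcal V_N=\{W_1,\dots,W_d\}$ and
\[\mathcal V_{j-1}=\mathcal V_j\cup\{W',\ \zeta_jW':\ W\in\mathcal V_j\},\qquad W'=W-\tfrac12(Wp_j)E_j .\]
The \emph{auxiliary fields} for $b$ are the $E_j$, the $F_j$ and the elements of $\mathcal V_0$. Their components belong to the algebra $\cO_b$ of holomorphic functions on $D_b(0)$ which are bounded together with all their derivatives along the $W_l$. The components of $X_b$ belong to the algebra $\cO_U$ of functions holomorphic near $\overline U$.

Let $\cO$ be one of these algebras. It contains $1$ and is closed under differentiation along the $f_j$ and under taking real parts. The identity
\[\beta[f_j,Z]=[f_j,\beta Z]-(f_j\beta)Z\]
shows, by induction on length, that the product of $\beta\in\cO$ with any bracket of the $f_j$ is a Lie polynomial in fields from $\cO f_1,\dots,\cO f_r$. By the choice of $U$, every field with components in $\cO$ is therefore a complex Lie polynomial in finitely many fields $\beta f_j$ with real $\beta\in\cO$.

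Express in this way each $X_b$ over $\cO_U$, and each auxiliary field for $b$ over $\cO_b$. \emph{The multipliers in \eqref{sys} are the restrictions to $M$ of the finitely many functions $\beta$ so used.} They are analytic, since $M\subset D_b(0)$.

\begin{prop}\label{slot}
Let $q$ be large and $\delta$ admissible. Let $Z$ be a real holomorphic field on $D_b(\delta)$ with $\|Z\|\le e^{q^2}\eps_q$. Then \eqref{sys} has a control of length at most $2^{-q}$ whose end-point map is holomorphic on $D_b(-\delta)$ and equals $\id+Z+O(\eps_q^{3/2})$ there.
\end{prop}

\begin{proof}
Truncate each $F_j$ to the terms with $k\le q$. This changes it by at most $C\exp(-2^q\delta)$ on $D_b(-\delta/2)$. We compute with the truncated auxiliary fields.

The fields $E_{j,n}=\zeta_j^nE_j$ satisfy $[E_{j,n},E_{j,n'}]=(n'-n)E_{j,n+n'}$. By Lemma~\ref{isol}, $E_{j,2^k}\in\cL(Cq^2)$ for $k\le q$. Adding the binary digits of $n$ in increasing order, we find that $E_{j,n}$ is short for $0\le n\le2^q$.

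For any field $V$ the Leibniz rule gives
\[[E_{j,n},\zeta_jV]-[E_{j,n+1},V]=\zeta_j^{n+1}\big(V+(Vp_j)E_j\big).\]
Since $W'+(W'p_j)E_j=W$, we obtain for every function $g$
\[\zeta_j^{n+1}gW=[E_{j,n},\,g\zeta_jW']-[E_{j,n+1},\,gW'].\]
By induction on $j$, the field $\zeta_1^{\alpha_1}\cdots\zeta_j^{\alpha_j}W$ is short whenever $W\in\mathcal V_j$ and all exponents are at most $2^q$. In particular $\zeta^\alpha W_l$ is short for $|\alpha|\le2^q$.

By Lemma~\ref{expand}, $\eps_q^{-1}Z=\sum c_{l\alpha}\zeta^\alpha W_l$ with $\sum|c_{l\alpha}|\le e^{2q^2}$. On $D_b(-\delta)$ the terms with $|\alpha|>2^q$ contribute at most $C\exp(2q^2-2^q\delta)\le\eps_q$. The other terms form a short Lie polynomial. By Lemma~\ref{pert} we may remove the truncation of the $F_j$, with a further error $\eps_q$.

The result is short also in the fields $\beta f_j$ with $\beta\in\cO_b$, which are real and bounded on $D_b(0)$. Apply Proposition~\ref{ext} to its real part.
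\end{proof}

The next lemma moves the faces near $b$. It holds for every $\rho\le\rho_0$.

\begin{lem}\label{push}
For $b\in A$ and small $s>0$ there is a control of length at most $Cs^c$ whose end-point map $Q=Q_{b,s}$ has the following properties. The maps $Q^{\pm1}$ are holomorphic and equal to $\id+O(s)$ on a fixed neighborhood of $\overline{\Omega(2\eta)}$. For $z\in\Omega(\eta)$,
\begin{align*}
|\varphi_a(Q^{\pm1}z)-\varphi_a(z)|&\le Cs&&\text{for all }a,\\
\varphi_a(Qz)&\le\max\{\varphi_a(z),-\eta/2\}-s/3&&\text{if }|a-b|\le8\kappa .
\end{align*}
\end{lem}

\begin{proof}
The field $X_b$ is a real Lie polynomial in control fields holomorphic on $U$. For a bracket $Z$ of length $m$ and small $t\in\R$, the classical commutator formula gives a control of length $O(|t|^{1/m})$ with end-point map $\id+tZ+O(|t|^{1+1/m})$, uniformly on compact subsets of $U$. Composing such maps we get $Q=\id-sX_b+o(s)$. This gives the first inequality.

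For the second, note that $\re p_j(Qz)=\re p_j(z)-s\re(X_bp_j)(z)+o(s)$. If $\re p_j(z)\ge-\eta$, use Lemma~\ref{geom}(d). Otherwise $\re p_j(Qz)\le-\eta+Cs$.
\end{proof}

\subsection{Steering near the identity}

\begin{defn}
A conjugation-invariant neighborhood $V$ of $M$ in $\cN$ is \emph{good} if every real holomorphic map $P:V\to\cN$ with $\|P-\id\|_V$ sufficiently small restricts to an attainable diffeomorphism of $M$.
\end{defn}

A neighborhood containing a good one is good. Note also that, since $\cN$ is a submanifold, a map $P$ close to the identity satisfies
\begin{equation}\label{log}
P=\id+Y+O(\|P-\id\|^2),\qquad Y(z)=\Pi_z(P(z)-z).
\end{equation}

\begin{prop}\label{local}
For $\rho=\rho_0$ the domain $\Omega(t)$ is good for every $t>0$.
\end{prop}

\begin{proof}
We may assume that $t$ is small. Write $t=\Lambda s$, where $\Lambda$ is a large constant, and put $\delta=s/6$. Suppose that $\delta$ is admissible for $q$ and that $\|P-\id\|_{\Omega(t)}\le\eps_q$.

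Take $Y$ from \eqref{log}. Lemma~\ref{cousin}, with the levels $t/2$, gives $-Y=\sum_bY_b$. Here $Y_b$ is bounded by $C\delta^{-C}\eps_q$ on the domain
\[\{\varphi_a<t/2\text{ for }a\in A_b,\quad\varphi_a<\eta\text{ for }a\notin A_b\}.\]
Let $Q=Q_{b,s}$. If $\Lambda/2\ge C+1$, with $C$ from Lemma~\ref{push}, then $Q^{-1}$ maps $D_b(\delta)$ into this domain. Thus $Z=Q_*Y_b$ satisfies the hypothesis of Proposition~\ref{slot}. Let $S$ be the resulting end-point map.

By Lemma~\ref{push} again, $Q$ maps $\Omega(\delta)$ into $D_b(-\delta)$, because $\delta-s/3=-\delta$. Hence the attainable map $S_b=Q^{-1}\circ S\circ Q$ is holomorphic on $\Omega(\delta)$. Taylor's formula for $Q^{-1}\circ\pi$ gives
\[S_b=\id+Y_b+O(\eps_q^{3/2})\quad\text{on }\Omega(\delta).\]
Let $R$ be the composition of all the $S_b$, in any order. It is attained by a control of length at most $C(s^c+2^{-q})$. By \eqref{comp} and \eqref{log},
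\[\|R\circ P-\id\|_{\Omega(\delta/2)}\le C\eps_q^{3/2}.\]

Fix an integer $B$ with $2^{B/2}\ge12\Lambda$. If $q$ is large, the hypothesis now holds with $(P,t,q)$ replaced by $(R\circ P,\ t/12\Lambda,\ q+B)$. Iterating, we obtain attainable maps $R_0,R_1,\dots$ such that $R_k\circ\cdots\circ R_0\circ P\to\id$ on $M$. The lengths of their controls decrease geometrically. The concatenated control attains the inverse of $P|_M$, so $P|_M$ is attainable.
\end{proof}

\subsection{Proof of Theorem \ref{T2}}

An analytic diffeomorphism may extend only to a neighborhood much thinner than $\Omega^{\rho_0}(0)$. We reach such neighborhoods by factorization. The following lemma is a real variant of the splitting lemmas of Cartan and Forstneri\v c \cite{Fo}. Here $\rho\le\rho_0$ is arbitrary.

\begin{lem}\label{split}
Let $|t_a|\le\eta/4$, $0<\gamma\le\eta/8$, and let $a',a''\in A$ satisfy $|a'-a''|>8\kappa$. Obtain $t'$ and $t''$ from $t$ by adding $\eta/4$ to the entries $a'$ and $a''$ respectively. If $\Omega(t'-\gamma)$ and $\Omega(t''-\gamma)$ are good, then $\Omega(t)$ is good.
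\end{lem}

\begin{proof}
Put $\delta_k=2^{-k}\gamma/8$, $\gamma_0=0$ and $\gamma_{k+1}=\gamma_k+2\delta_k$, so that $\gamma_k<\gamma/2$. Start with $P_0=P$. Suppose that $P_k$ is real and $\mu_k$-close to the identity on $\Omega(t-\gamma_k)$.

Apply Lemma~\ref{cousin} to the field $Y$ associated with $P_k$ by \eqref{log}. No set $A_b$ contains both $a'$ and $a''$. Grouping the terms accordingly, we get $Y=Y_k'+Y_k''$. These fields are real and bounded by $C\delta_k^{-C}\mu_k$ on $\Omega(t'-\gamma_k-\delta_k)$ and $\Omega(t''-\gamma_k-\delta_k)$ respectively. Put
\[P_{k+1}=e^{-Y_k'}\circ P_k\circ e^{-Y_k''}.\]
By \eqref{comp}, $\mu_{k+1}\le C\delta_k^{-C}\mu_k^2$. Hence $\sum_k\delta_k^{-C}\mu_k$ converges for small $\mu_0$, and tends to $0$ with $\mu_0$.

Again by \eqref{comp} and the Cauchy inequalities, the limits
\[P'=\lim_k e^{Y_0'}\circ\cdots\circ e^{Y_k'},\qquad P''=\lim_k e^{Y_k''}\circ\cdots\circ e^{Y_0''}\]
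exist on $\Omega(t'-\gamma)$ and $\Omega(t''-\gamma)$ respectively. They are real, and they tend to the identity with $\mu_0$. For small $\mu_0$ both are therefore attainable, and $P=P'\circ P''$ on $M$.
\end{proof}

\begin{lem}\label{descent}
If $\Omega^\rho(t)$ is good for every scalar $t>0$, then $\Omega^\rho(-\gamma)$ is good for some $\gamma>0$.
\end{lem}

\begin{proof}
For $I\subset A$ let $t^I$ have the entries $\eta/4$ on $I$ and $0$ elsewhere. Fix a small $s$ and put $\gamma=s/6$. We show by descending induction on $|I|$ that $\Omega(t^I-2^{|I|-|A|}\gamma)$ is good. The case $I=\emptyset$ is the assertion.

Suppose first that $A\setminus I$ has diameter at most $8\kappa$. Take $b\in A\setminus I$, or any $b$ if $I=A$. By Lemma~\ref{push}, $Q=Q_{b,s}$ maps $\Omega(\gamma)$ into $\Omega(t^I-\gamma)$. If $P$ is close to the identity on the latter domain, then $Q^{-1}\circ P\circ Q$ is close to the identity on the good domain $\Omega(\gamma)$. So this conjugate is attainable, and so is $P$. Thus $\Omega(t^I-\gamma)$ is good, which suffices.

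Otherwise choose $a',a''\notin I$ with $|a'-a''|>8\kappa$. Apply Lemma~\ref{split} with $t=t^I-\gamma'$ and the loss $\gamma'=2^{|I|-|A|}\gamma$. Its hypotheses are the induction hypotheses for $I\cup\{a'\}$ and $I\cup\{a''\}$.
\end{proof}

Consider the set of $\rho\le\rho_0$ such that $\Omega^\rho(t)$ is good for all $t>0$. It contains $\rho_0$ by Proposition~\ref{local}. Suppose that its infimum $\rho_1$ is positive. The functions $\varphi_a$ depend continuously on $\rho>0$, uniformly on $U$. Hence $\Omega^{\rho_1}(t)\supset\Omega^\rho(t/2)$ for $\rho$ close to $\rho_1$, and $\rho_1$ belongs to the set. By Lemma~\ref{descent} some $\Omega^{\rho_1}(-\gamma)$ is good. This domain lies in $\Omega^\rho(0)$ for $\rho$ slightly less than $\rho_1$, a contradiction.

So the infimum is $0$. By Lemma~\ref{geom}(a) the domains $\Omega^\rho(\eta)$ shrink to $M$ as $\rho\to0$. Thus \emph{every conjugation-invariant neighborhood of $M$ is good}.

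Now let $P\in\Diff(M)$. Approximate finitely many members of a smooth isotopy by polynomial maps followed by $\pi$. This gives analytic diffeomorphisms $\id=P_0,P_1,\dots,P_k=P$ such that all the maps
\[R_\tau=\pi\circ\big((1-\tau)P_i+\tau P_{i+1}\big),\qquad\tau\in[0,1],\]
are diffeomorphisms. For each $i$, both $R_\tau$ and $R_\tau^{-1}$ are analytic jointly in $\tau$ and $x$. Hence, for small $|\tau'-\tau|$, the map $R_{\tau'}\circ R_\tau^{-1}$ is holomorphic and close to the identity on a fixed neighborhood of $M$. It is therefore attainable, and $P$ is a finite product of such maps. \qed

\subsection{Proofs of Corollary \ref{cor} and Proposition \ref{drift}}

\begin{proof}[Proof of Corollary \ref{cor}]
(a) The isotopy extension theorem gives a smooth diffeomorphism $P$, isotopic to the identity, with $P\circ\alpha=\omega$. By Cartan's theorems in the real analytic case \cite{Ca}, the map $\omega\circ\alpha^{-1}$ extends to an analytic map $G_0:M\to\R^d$, and the ideal of $\alpha(\Theta)$ has finitely many analytic generators $G_i$. Write $P=G_0+\sum_{i\ge1}G_iv_i$ with smooth maps $v_i$. Replace the $v_i$ by analytic $C^1$-approximations and compose with $\pi$. The result lies in $\Diff(M)$ and still takes $\alpha$ to $\omega$.

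(b) We follow Moser \cite{Mo}. For densities $\varrho_0,\varrho_1$ with respect to the induced Riemannian volume, solve $\Delta\phi=\varrho_0-\varrho_1$. The solution is analytic by elliptic regularity. The time-one map of the field $\nabla\phi/((1-t)\varrho_0+t\varrho_1)$ lies in $\Diff(M)$ and transports $\varrho_0$ to $\varrho_1$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{drift}]
Choose $U$ so that $f_0$ is also holomorphic near $\overline U$. Call a diffeomorphism \emph{fast} if it is a time-$T$ map of the system with drift for every sufficiently small $T>0$. Fast diffeomorphisms form a semigroup.

Let $q_0,q_1,\dots$ be the successive values of $q$ in the proof of Proposition~\ref{local}. Given $T\le\eps_{q_0}^2$, compress the control of the $k$-th step to the duration $T\eps_{q_k}^2/\sum_i\eps_{q_i}^2\le\eps_{q_k}^2$. Along the trajectories of this step, the integral of the Lipschitz constant of the controlled field is $O(1+2^{-q}/\delta)=O(1)$. By Gronwall's lemma the drift changes $R_k$ by $O(\eps_{q_k}^2)$, which does not affect the iteration.

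Thus the inverses of all real maps close to the identity on $\Omega^{\rho_0}(t)$ are fast. Since $t>0$ is arbitrary, so are these maps themselves. In particular $Q_{b,s}^{\pm1}$ are fast for small $s$. The rest of the proof of Theorem~\ref{T2} uses only compositions of such maps, so every element of $\Diff(M)$ is fast. Repeating the identity, which is fast, we can fill any prescribed time.
\end{proof}

\section{Appendix}

\subsection{Proof of Proposition \ref{ext}}

Let $m=\lceil Cq^3\rceil$. The field $Z$ is a real combination, with coefficients of total modulus at most $(2e)^m$, of the fields
\[Z_I=\ad g_{i_1}\cdots\ad g_{i_k}\,g_{i_0},\qquad k<m .\]
Put $G_w=e^{w_kg_{i_k}}\circ\cdots\circ e^{w_1g_{i_1}}$, and let $\Phi(w)=G_w^*g_{i_0}$ be the pull-back. Then
\[Z_I=\partial_{w_1}\cdots\partial_{w_k}\Phi(0).\]
Let $R=c\delta/m$ with a small $c$. For complex $|w_i|\le R$, the map $G_w$ moves the points of $D(-\delta/4)$ by a small multiple of $\delta$. On $D(-\delta/2)$ its differential therefore differs from the identity by at most $1/2$. So $\Phi$ is holomorphic in $w$ and bounded by a constant on $D(-\delta/2)$.

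Put $L=q^{10}$ and $\tau=\exp(-2q^4)$, so that $L\tau\le R/2$. Differentiating the Lagrange interpolation polynomial gives the formula
\[\Delta\phi=\frac1\tau\sum_{0<|\nu|\le L}\lambda_\nu\phi(\nu\tau),\qquad\lambda_\nu=\frac{(-1)^{\nu+1}(L!)^2}{\nu\,(L-\nu)!\,(L+\nu)!}.\]
It satisfies $\Delta\phi=\phi'(0)$ for polynomials of degree at most $2L$, and $|\lambda_\nu|\le1$. If $\phi$ is holomorphic and $|\phi|\le1$ in the disc of radius $R$, then $|\Delta\phi|$ and $|\phi'(0)|$ are at most $2L/\tau$. The Taylor remainder of $\phi$ gives
\[|\Delta\phi-\phi'(0)|\le(2L/\tau)\,4^{-L}.\]

Apply $\Delta$ in each of the variables $w_i$. This approximates $Z_I$, within $Cm(2L/\tau)^m4^{-L}$, by a combination of at most $(2L)^m$ values $\Phi(w)$ at real points with $|w_i|\le L\tau$. The total modulus of its coefficients is at most $(2L/\tau)^m\le\exp(Cq^7)$. There are at most $\exp(Cq^3)$ indices $I$. Summing over them, we get for large $q$
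\[\Big\|Z-\sum_\nu c_\nu G_\nu^*g_{i_\nu}\Big\|_{D(-\delta/2)}\le\exp(-q^{10}),\qquad\sum_\nu|c_\nu|\le\exp(q^8).\]
The sum has at most $\exp(q^4)$ terms, the $c_\nu$ are real, and each $G_\nu$ is attained by a control of length at most $mL\tau$.

Let $S$ be the composition of the maps
\[G_\nu^{-1}\circ e^{\eps_qc_\nu g_{i_\nu}}\circ G_\nu=\exp\big(\eps_qc_\nu G_\nu^*g_{i_\nu}\big).\]
Its control has length at most $2mL\tau e^{q^4}+\eps_qe^{q^8}\le2^{-q}$. Since $2^{-q}/\delta\to0$, the trajectories from $D(-\delta)$ stay in $D(-\delta/2)$. By \eqref{comp},
\[\|S-\id-\eps_qZ\|_{D(-\delta)}\le\eps_qe^{-q^{10}}+C\delta^{-1}\eps_q^2e^{2q^8}\le\eps_q^{3/2}.\qquad\qed\]

\subsection{Proof of Lemma \ref{geom}}

After a generic rotation of $\R^d$, the coordinate functions have finitely many critical points $x_*$ on $M$. The affine normal spaces to $M$ at these points have positive codimension. A volume count shows that every ball of radius $\kappa/4$ contains an open set of points at distance at least $c\kappa$ from all these spaces, with $c$ independent of $\kappa$.

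We can therefore choose a finite set $A$ which affinely spans $\R^d$, has a point within $\kappa/2$ of each point of $M$, and satisfies
\begin{equation}\label{net}
|\Pi_{x_*}(x_*-a)|\ge c\kappa\qquad\text{for all }x_*\text{ and all }a\in A .
\end{equation}
Shrink $U$ so that $x=\re z$ is within $\kappa$ of $A$ for all $z\in U$. We first fix a small $\kappa$, and then let $\rho\to0$. Constants in $O(\cdot)$ may depend on $\kappa$ and $A$, whereas $C_M$ depends only on the embedded manifold.

(a), (b). On $M$ we have $\varphi_a\le-1$. Let $z\in\Omega(2\eta)$, and let $a'\in A$ be nearest to $x$, so that $K|x-a'|^2\le\eta$. The inequality $\varphi_{a'}<2\eta$ gives $|y|_\infty<2\rho$. If $\varphi_a(z)\ge-\eta$, then
\[K|x-a|^2=K|x-a'|^2+\varphi_{a'}-\varphi_a\le4\eta ,\]
which is (b).

Points of $U$ have the form $z=\pi(x_0+iv)$, with $x_0\in M$, $v\in T_{x_0}M$ and $|v|$ comparable to $|y|$. On $\Omega(2\eta)$ we therefore have $|v|\le C_M\rho$ and
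\begin{equation}\label{tay}
G(z)=G(x_0)+iD_vG(x_0)+O(\rho^2)
\end{equation}
for any fixed holomorphic $G$. In particular $y=v+O(\rho^2)$ and $\Omega(2\eta)\Subset U$. It follows that $h$ maps $\Omega(2\eta)$ properly into the polydisc.

Since $\im\psi_a=O(\rho)$, we have $\psi_a=-\frac12\log(h_{a,1,+}h_{a,1,-})$, with the principal branch. The differences $\psi_a-\psi_{a'}$ are affine functions of $z$. They determine $z$, because $A$ affinely spans $\R^d$. This gives the holomorphic left inverse, and (a) follows.

(c) At a critical point of $p_j$ we have $\mp i\Pi_ze_l=2K\rho\,\Pi_z(z-a)$. By \eqref{tay}, the imaginary and real parts of this equation read
\[\Pi_{x_0}e_l=O(\rho^2),\qquad\pm(D_v\Pi)e_l=2K\rho\,\Pi_{x_0}(x_0-a)+O(\rho^2).\]
Suppose that such points exist in $\Omega(2\eta)$ along a sequence $\rho\to0$. Then a limit point of $x_0$ is one of the $x_*$, and $2K|\Pi_{x_*}(x_*-a)|\le C_M$. By \eqref{net} the left-hand side is at least $2c\eta/\kappa$. For small $\kappa$ this is a contradiction.

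(d) By (b) we have $|x-a|\le2\kappa$ and $|x-b|\le10\kappa$. By \eqref{tay},
\[\im X_b(z)=v+(D_v\Pi)(x_0-b)+O(\rho^2).\]
The hypothesis $\re p_j\ge-\eta$ gives $\pm y_l/\rho\ge1-\eta-O(\rho^2)$. Moreover $|X_b\psi_a|\le2K|z-a|\,|X_b|\le70\eta$ for small $\rho$. Therefore
\[\re X_bp_j=\pm\im(X_b)_l/\rho-\re X_b\psi_a\ge1-71\eta-C_M\kappa-O(\rho)\ge1/2 .\qquad\qed\]

\subsection{Proof of Lemma \ref{expand}}

We use the standard $L_2$ extension method. Let $\Delta(t)\subset\C^N$ be the polydisc with radii $e^{t_a}$, and let $V=h(\Omega(2\eta))$. Let $G=(G_1,\dots,G_k)$ generate the ideal sheaf of $V$ near $\overline{\Delta(3\eta/2)}$. Then $|G|$ is comparable there to the distance from $V$. Let $H$ be the left inverse of $h$, followed by $\pi$.

If $w\in\Delta(t+\delta/2)$ and $|G(w)|\le c\delta$ with a small $c$, then $H(w)\in\Omega(t+\delta)$. Take a smooth function $\chi$ equal to $1$ on $[0,1/2]$ and to $0$ on $[3/4,\infty)$, and put
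\[\tilde Y=\chi(|G|/c\delta)\,Y\circ H\quad\text{on }\Delta(t+\delta/2).\]
The form $\bar\partial\tilde Y$ is bounded by $C\|Y\|/\delta$ and vanishes where $|G|<c\delta/2$. Apply H\"ormander's theorem \cite[Theorem~4.4.2]{Ho} on this bounded pseudoconvex domain, with the plurisubharmonic weight $2N\log|G|$. It gives $u$ with $\bar\partial u=\bar\partial\tilde Y$ and
\[\int|u|^2|G|^{-2N}\le C\int|\bar\partial\tilde Y|^2|G|^{-2N}\le C\delta^{-2N-2}\|Y\|^2 .\]
Near $V$ the function $u$ is holomorphic. Since $|G|^{-2N}$ is not integrable near any point of $V$, we have $u=0$ on $V$.

Thus $\hat Y=\tilde Y-u$ is holomorphic on $\Delta(t+\delta/2)$, satisfies $\hat Y\circ h=Y$, and has $L_2$-norm at most $C\delta^{-C}\|Y\|$. By the mean value inequality, a bound of the same form holds for its supremum on $\Delta(t+\delta/4)$. The Cauchy inequalities for its Taylor coefficients give the required expansion. \qed

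\end{document}
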